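\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fl}{\mathrm{Fl}}

\title{The simplicity of groups of real analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Herman proved that the identity component of the group of real analytic diffeomorphisms of a torus is simple, and conjectured the same for every closed connected real analytic manifold. We prove this conjecture. We also prove its Hamiltonian, volume preserving and contact analogues, and show that the corresponding groups of isotopy classes are perfect.

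An analytic diffeomorphism cannot be cut into pieces of small support. We therefore replace the manifold by the pro-object of its complex neighbourhoods, where families of diffeomorphisms can be cut into pieces that are thin only near one cotangent direction. Any non-trivial normal subgroup contains elements which thicken these pieces, and a fixed point argument completes the proof. No small divisors occur.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}\label{overview}

Many structure theorems for groups of diffeomorphisms begin with \emph{fragmentation}: a diffeomorphism close to the identity is a product of diffeomorphisms supported in small balls. The best known is Thurston's theorem that $\Diff_0^\infty(M)$ is simple for every closed connected manifold $M$ \cite{Thu74}. In the real analytic setting this first step fails, because a diffeomorphism which is the identity on an open set is the identity everywhere. Herman nevertheless proved simplicity for tori \cite{Her75}, and conjectured that it holds in general (see \cite[Introduction]{Tsu09}). We confirm this.

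\begin{atheorem}\label{A}
Let $M$ be a closed connected real analytic manifold of dimension $n\geq 1$. The group $\Diff_0^\omega(M)$ of real analytic diffeomorphisms isotopic to the identity is simple.
\end{atheorem}

The proof treats the four classical geometries together. Each consists of an analytic structure $\sigma$ on $M$, a vector bundle $E$ of potentials, and an operator $D$ from sections of $E$ to vector fields:
\begin{itemize}
\item[(G)] There is no structure, $E=TM$, and $D=\id$.
\item[(H)] $\sigma$ is a symplectic form, $E=M\times\R$, and $\iota_{Du}\sigma=du$.
\item[(V)] $\sigma$ is a volume form, $n\geq3$, $E=\Lambda^{n-2}T^*M$, and $\iota_{Du}\sigma=du$.
\item[(C)] $\sigma$ is the kernel of an analytic contact form, $n\geq 3$, $E=TM/\sigma$, and $Du$ is the contact vector field which projects to $u$.
\end{itemize}
Put $\g^\infty=D\,\Gamma^\infty(E)$ and $\g=D\,\Gamma^\omega(E)$. Let $G^\infty$ be the group of time one maps of smooth time dependent vector fields in $\g^\infty$, with the $C^\infty$ topology.

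An \emph{analytic isotopy} is a path $(f_t)_{t\in[0,1]}$ in $G^\infty$, with $f_0=\id$, such that on each of finitely many closed intervals covering $[0,1]$ the map $(t,x)\mapsto f_t(x)$ is real analytic and is generated by vector fields in $\g$. Let $G$ be the group of endpoints of analytic isotopies. Let $\widetilde G$ be the group of analytic isotopies modulo homotopy in $G^\infty$ with fixed endpoints, under pointwise multiplication. In case (G) we have $G=\Diff_0^\omega(M)$ (Lemma \ref{approx}). In case (H), $G$ is the group of analytic Hamiltonian diffeomorphisms.

\begin{atheorem}\label{B}
In each of the cases {\rm (G), (H), (V), (C)}, a normal subgroup of $\widetilde G$ with non-trivial image in $G$ is equal to $\widetilde G$. In particular, $G$ is simple and $\widetilde G$ is perfect.
\end{atheorem}

Here is the idea. An analytic diffeomorphism extends to a thin complex neighbourhood, or \emph{tube}, around $M$. These tubes form a pro-object, and their thickness may vary with the point and with the imaginary direction. We cannot make a diffeomorphism trivial outside a small set. We can, however, factor a family of diffeomorphisms into pieces each of which extends to a \emph{thick} tube outside a small set of cotangent directions.

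Now let $N$ be a non-trivial normal subgroup. It is dense in the smooth group, so it contains an element which stretches $M$ in any given cotangent direction. Conjugating each piece by such an element makes it thick everywhere, and changes nothing modulo $N$. Thus every family is congruent modulo $N$ to a family on a tube three times as thick (Theorem \ref{thicken}).

Restriction from the thick tube to the thin one is a compact operator. This reduces the linearised problem to a finite dimensional one, which we solve by elliptic regularity. The implicit function theorem then shows that every family is locally constant modulo $N$.

\subsection{Applications to geometric topology}

Theorem \ref{B} gives the analytic versions of some familiar consequences of Thurston's theorem. Write $G^\delta$ for $G$ with the discrete topology.

\begin{acorollary}\label{Cor}
In all four cases, every element of $G$ is a finite product of time one maps of autonomous vector fields in $\g$. In case {\rm (G)}, moreover:
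\begin{enumerate}
\item The homotopy fibre of $BG^\delta\to BG^\infty$ has vanishing first integral homology.
\item Let $Y\to\Sigma$ be a smooth $M$-bundle over a closed connected oriented surface, with structure group $\Diff^\infty_0(M)$. There is a degree one map of surfaces $\Sigma'\to\Sigma$ such that the pullback of $Y$ admits a flat structure with real analytic holonomy.
\end{enumerate}
\end{acorollary}

\subsection{Organisation}

Part \ref{foundations} is complex analysis and makes no reference to a normal subgroup. In \S\ref{tubes} we introduce tubes and the groups of families over them. In \S\ref{descent} we factor families along a cover of a tube by two tubes.

Part \ref{diffeos} applies this to a normal subgroup. In \S\ref{thickening} we prove the thickening theorem. In \S\ref{simplicity} we solve the linearised problem, and then prove the results stated above. Conventions are collected at the end.

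\subsection{Relation to other work}

Herman's theorem \cite{Her75} rests on the linearisation of perturbed Diophantine translations. Tsuboi \cite{Tsu09} proved that $\Diff_0^\omega(M)$ is \emph{perfect} when $M$ is a principal circle bundle, when $M$ has a special semi-free circle action, and when $M$ has dimension $2$ or $3$ and a non-trivial circle action. To our knowledge, simplicity was known only for tori, and perfectness only in the presence of a circle action. See \cite{Nar24} for a survey of the smooth theory, and \cite{KMM26} for a recent comparison of smooth and analytic foliations in codimension one. We use the smooth simplicity theorems of Thurston, Banyaga and Rybicki, but only to see that $N$ is dense.

Our strategy has a parallel in Clough's proof of the differentiable Oka principle \cite[\S7.2]{Clo23}. The retractions needed there do not exist. Clough replaces cubes by pro-objects, so that an extension problem need only be solved after passing to another stage of the pro-system; he tests everything on families, and glues the solutions along a cover. We treat the missing cut-off functions in a similar way, with tubes in place of his squishy cubes. No theorem of \cite{Clo23} is invoked.

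The other ingredients also have precedents. Proposition \ref{split} is a version of Forstneri\v{c}'s splitting lemma \cite[Th.~4.1]{For03}, and we follow his iteration. We give the proof because we need holomorphic parameters and a real structure. Enlarging a domain by successive bumps, and deducing finiteness from compactness of restriction, is Grauert's method \cite{Gra58}. That analytic expansion yields compact operators is familiar from Ruelle's work \cite{Rue76}. Finally, proving that $f$ is trivial in a quotient by solving $fu\equiv u$ for $u$, after conjugating by a dilation, is Mather's device \cite{Mat74}.

\part{Foundations}\label{foundations}

\section{Tubes and families}\label{tubes}

\subsection{Basic definitions and properties}

Embed $M$ analytically in some $\R^d$ \cite{Gra58}, and give it the induced metric. The nearest point retraction onto $M$ extends to a holomorphic retraction $\varpi$ from a neighbourhood of $M$ in $\C^d$ onto a complex submanifold $X$ of dimension $n$. It commutes with complex conjugation. After shrinking $X$, the map
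\[
 \jmath(x,v)=\varpi(x+iv)
\]
is a diffeomorphism from a disc bundle in $TM$ onto $X$, and it carries $v\mapsto -v$ to conjugation. We may assume that $\sigma$ extends to a holomorphic structure of the same kind on $X$.

\begin{definition}
Let $SM$ be the unit sphere bundle of $M$. A \emph{body} is a set
\[
 K=\{tu : u\in SM,\ 0\leq t\leq\rho_K(u)\}\subseteq TM,
\]
where the \emph{profile} $\rho_K:SM\to(0,\infty)$ is smooth and even. It is \emph{strongly convex} if its fibres are convex with positively curved boundary; for $n=1$ this is no condition. For small $r>0$ the associated \emph{tube} is the compact set $K_r=\jmath(rK)\subseteq X$. Its interior is denoted by $K_r^\circ$. We write $T$ for the unit disc bundle.
\end{definition}

\begin{lemma}\label{stein}
For all sufficiently small $r$ the following hold.
\begin{enumerate}
\item If $K$ is strongly convex, then $K_r^\circ$ is Stein.
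\item If $h$ is an analytic diffeomorphism of $M$, and the body $K'$ lies in the interior of $dh(K)$, then the holomorphic extension of $h$ satisfies $K'_r\subseteq h(K_r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend analytic coordinates on $M$ to holomorphic coordinates $z$ on $X$. In these, $\jmath(x,v)=x+iv+O(|v|^2)$.

For 1, let $q$ be the square of the fibrewise gauge function of $K$. Away from the zero section it is smooth, with positive definite fibrewise Hessian. Put $z=x_0+rw$ with $x_0\in M$. As $r\to0$, the defining function $r^{-2}q\circ\jmath^{-1}$ of $K_r$ converges to $q(x_0,\operatorname{Im}w)$. The convergence is in $C^2$ on compact sets where $\operatorname{Im}w\neq0$, uniformly in $x_0$, and the limit is strictly plurisubharmonic. So $K_r^\circ$ is strongly pseudoconvex for small $r$. As $X\subseteq\C^d$ carries a strictly plurisubharmonic function, $K_r^\circ$ is Stein \cite{Gra58}.

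For 2, write $h^{-1}(\jmath(x,rv))=\jmath(x',rv')$. Then $(x',v')$ converges to $(dh)^{-1}(x,v)$ as $r\to 0$, uniformly on $K'$.
\end{proof}

\subsection{Cartan pairs}

\begin{definition}
Two bodies $A,B$ form a \emph{Cartan pair} if the sets $\{\rho_A>\rho_B\}$ and $\{\rho_B>\rho_A\}$ have disjoint closures in $SM$, and $A\cup B$ is strongly convex.
\end{definition}

The first condition ensures that $A\cap B$ and $A\cup B$ are bodies.

We construct Cartan pairs using support functions $H_K(\xi)=\max_{v\in K_x}\xi(v)$, where $\xi\in T_x^*M\setminus0$. The support functions of strongly convex bodies are exactly the smooth, positive, even, $1$-homogeneous functions whose fibrewise Hessian is positive definite transversally to the radial direction. Inclusions of convex bodies correspond to inequalities of support functions. The boundary point of $K$ with outer conormal $\xi$ is the fibre derivative of $H_K$ at $\xi$, and this identifies the cosphere bundle with $\partial K$.

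\begin{lemma}\label{bump}
Let $K\subseteq A$ and $Q$ be strongly convex bodies. Assume that $H_Q<\frac12H_K$ on the support of $H_A-H_K$. Then there is a body $B\supseteq Q$ such that $(A,B)$ is a Cartan pair with $A\cap B=K$.
\end{lemma}

\begin{proof}
Choose a smooth convex function $\mu\geq\max(1,\tau)$ of $\tau\geq0$, equal to $1$ for $\tau\leq\frac12$ and to $\tau$ for $\tau\geq\frac32$. The function $(s,t)\mapsto s\mu(t/s)$ is convex and $1$-homogeneous. Its two partial derivatives are non-negative and never both zero. Hence
\[
 H_U=H_A\cdot\mu(H_Q/H_A)
\]
is the support function of a strongly convex body $U\supseteq A\cup Q$. Moreover $H_U=H_A$ near the support of $H_A-H_K$.

Let $u\in SM$, and let $\xi$ be the outer conormal of $A$ at $\rho_A(u)u$. Near $\xi$ the function $H_A$ agrees with $H_K$ or with $H_U$. So near $u$ the function $\rho_A$ agrees with $\rho_K$ or with $\rho_U$. In other words, $\rho_A-\rho_K$ and $\rho_U-\rho_A$ have disjoint supports. Define $B$ by
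\[
 \rho_B=\rho_K+\rho_U-\rho_A .
\]
Then $(A,B)$ is a Cartan pair with intersection $K$ and union $U$.

It remains to check that $\rho_Q\leq\rho_B$. Where $\rho_A=\rho_K$ we have $\rho_B=\rho_U\geq\rho_Q$. Suppose instead that $\rho_A(u)>\rho_K(u)$, so that $\rho_B(u)=\rho_K(u)$. The point $w=\rho_K(u)u$ lies in the interior of $A$. The outer conormal $\xi'$ of $K$ at $w$ therefore satisfies $H_A(\xi')>\xi'(w)=H_K(\xi')$. By assumption $H_Q(\xi')<\xi'(w)$, so $w\notin Q$.
\end{proof}

\subsection{Families}

A \emph{parameter space} is the complexification $P$ of a real Banach space. An example is the space $H^\infty(K_r^\circ,\C^d)$ of bounded holomorphic maps, whose real elements are those commuting with conjugation.

\begin{definition}
A \emph{family} on a tube $Z$, parametrised by $P$, is a germ along $\{0\}\times Z\subseteq P\times X$ of a holomorphic map $(p,z)\mapsto f_p(z)\in X$ such that
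\[
 f_0=\id,\qquad f_{\bar p}(\bar z)=\overline{f_p(z)} .
\]
Families form a group $\cD_P(Z)$ under composition in $z$.
\end{definition}

It is the passage to germs which makes this a group: products and inverses exist after shrinking the neighbourhoods of $0$ and of $Z$. Restriction to a smaller tube is injective, and we omit it from the notation.

As $Z$ is compact, a family is represented by a holomorphic map $p\mapsto f_p-\id$ from a ball in $P$ to $H^\infty(Z',\C^d)$, for some neighbourhood $Z'$ of $Z$. Its \emph{derivative} $\dot f$ at $0$ is a bounded linear map from $P$ to the bounded holomorphic vector fields on $Z'$. The derivative of a product is the sum of the derivatives.

In cases (H) and (V), let $k$ be the degree of $\sigma$. A family preserving $\sigma$ has a \emph{flux} $\Fl(f_p)\in H^{k-1}(M;\C)$. Its value on a cycle in $M$ is the integral of $\sigma$ over the chain swept out by $t\mapsto\varpi(x+t(f_p(x)-x))$. By Stokes' theorem any other small homotopy gives the same value, and the flux is additive. It is holomorphic in $p$, and its derivative along a path generated by $Y_t$ is $[\iota_{Y_t}\sigma]$. In cases (G) and (C) we set $\Fl=0$.

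\begin{definition}
A family is \emph{admissible} if it preserves $\sigma$ and has zero flux. The admissible families form a subgroup $\cG_P(Z)\subseteq\cD_P(Z)$.
\end{definition}

An analytic vector field in $\g^\infty$ has an analytic potential, and so lies in $\g$. In case (V) this follows from Hodge theory for our analytic metric. Consequently the derivative of an admissible family takes values in $\g\otimes\C$.

In cases (H) and (V), choose analytic vector fields $Z_j$ such that the forms $\iota_{Z_j}\sigma$ are closed and represent a basis of $H^{k-1}(M;\R)$. For $t\in H^{k-1}(M;\C)$ let $\psi_t$ be the time one map of $\sum t_jZ_j$. This is a family on every sufficiently thin tube. It preserves $\sigma$, and $\Fl(\psi_t)=t$. In the other two cases put $\psi=\id$.

\section{Descent for families}\label{descent}

In this section the bound on $r$ depends on the bodies, but not on $P$ or on the family.

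\subsection{The splitting lemma}

\begin{proposition}\label{split}
Let $(A,B)$ be a Cartan pair, and put $C=A\cap B$. For all sufficiently small $r$, every $\gamma\in\cD_P(C_r)$ can be written as $\beta\alpha^{-1}$ with $\alpha\in\cD_P(A_r)$ and $\beta\in\cD_P(B_r)$.
\end{proposition}

\begin{proof}
Put $U=A\cup B$, and take $r$ so small that $U_s^\circ$ is Stein for $s\leq 2r$. Choose $r<s_\infty<s_0\leq2r$ such that $\gamma$ is represented on $C_{s_0}^\circ$. Implicit constants below are independent of $s\in[r,s_0]$, of $\delta$, of $p$ and of $k$. For $K=A,B,C$, the tube $K_{s-\delta}$ is at distance $\gtrsim\delta$ from $X\setminus K_s^\circ$, since the profiles are smooth.

\smallskip\noindent\underline{The linear problem:}
The closures of $\bigcup_s(A_s^\circ\setminus B_s^\circ)$ and $\bigcup_s(B_s^\circ\setminus A_s^\circ)$ are disjoint. Choose a smooth conjugation invariant real function $\chi$ which equals $0$ near the first and $1$ near the second.

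For $c\in H^\infty(C_s^\circ,\C^d)$, the form $c\,\bar\partial\chi$ extends by zero to a smooth $\bar\partial$-closed form on $U_s^\circ$. By H\"ormander's estimate there is a solution of $\bar\partial w=c\,\bar\partial\chi$ on $U_s^\circ$ with $\|w\|_{L^2}\lesssim\|c\|_\infty$. To see that the constant is uniform, apply \cite[Ch.~VIII, \S6]{Dem} to the anticanonical bundle with the weight $e^{-\lambda|z|^2}$. For large $\lambda$ its curvature dominates the K\"ahler form on all of $U_{2r}$. We take the solution of least norm, which is linear in $c$ and compatible with conjugation. Then
\[
 a=w-\chi c\quad\text{on }A_s^\circ,\qquad b=w+(1-\chi)c\quad\text{on }B_s^\circ
\]
are holomorphic, and $b-a=c$ on $C_s^\circ$. The mean value inequality gives
\begin{equation}\label{cousin}
 \sup_{A_{s-\delta}}|a|+\sup_{B_{s-\delta}}|b|\lesssim\delta^{-n}\|c\|_\infty .
\end{equation}

\smallskip\noindent\underline{The iteration:}
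Put $s_k=s_\infty+2^{-k}(s_0-s_\infty)$ and $\delta_k=(s_k-s_{k+1})/4$, and start with $\gamma_0=\gamma$. Suppose that $\gamma_k$ is defined on $C_{s_k}^\circ$. Put
\[
 c=\gamma_k-\id,\qquad \varepsilon_k=\|c\|_\infty,\qquad \eta_k=\delta_k^{-n}\varepsilon_k .
\]
With $a,b$ as above for $s=s_k$, define $\alpha_k=\varpi\circ(\id+a)$ and $\beta_k=\varpi\circ(\id+b)$. By \eqref{cousin} these are within $O(\eta_k)$ of the identity on the tubes of radius $s_k-\delta_k$. By Cauchy's estimates their differentials are within $O(\eta_k/\delta_k)$ of the identity at radius $s_k-2\delta_k$.

Provided that $\eta_k/\delta_k$ is small, $\beta_k$ therefore has an inverse with bounded differential at radius $s_k-3\delta_k$, and
\[
 \gamma_{k+1}=\beta_k^{-1}\circ\gamma_k\circ\alpha_k
\]
is defined on $C_{s_{k+1}}^\circ$. Since $\varpi(z+c(z))=z+c(z)$, we have $c(z)=d\varpi_z(c(z))+O(\varepsilon_k^2)$. Hence
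\[
 \gamma_k(\alpha_k(z))-\beta_k(z)=d\varpi_z\big(a(z)+c(z)-b(z)\big)+O\big(\eta_k^2+\varepsilon_k\eta_k/\delta_k\big).
\]
The first term on the right vanishes. So $\varepsilon_{k+1}\leq L\,2^{(2n+1)k}\varepsilon_k^2$ for some constant $L$.

The numbers $e_k=L\,2^{(2n+1)(k+1)}\varepsilon_k$ thus satisfy $e_{k+1}\leq e_k^2$, and $\eta_k/\delta_k\lesssim e_k$. We have $\varepsilon_0=O(\|p\|)$. So for $p$ in a small ball the proviso holds for all $k$, and $\sum\eta_k/\delta_k$ converges uniformly in $p$.

The composites $\alpha_0\cdots\alpha_k$ and $\beta_0\cdots\beta_k$ then have uniformly bounded differentials at radius $s_{k+1}$. They converge uniformly on $A_{s_\infty}^\circ$ and $B_{s_\infty}^\circ$ to maps $\alpha$ and $\beta$. Every step is holomorphic in $p$, compatible with conjugation, and trivial for $p=0$, so $\alpha$ and $\beta$ are families. Passing to the limit in $\gamma\,\alpha_0\cdots\alpha_k=\beta_0\cdots\beta_k\,\gamma_{k+1}$ gives $\gamma\alpha=\beta$.
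\end{proof}

\subsection{Geometric structures}

Readers interested only in Theorem \ref{A} may skip this subsection, since in case (G) every family is admissible. We begin with the theorems of Moser and Gray for families.

\begin{lemma}\label{moser}
Let $K$ be strongly convex and let $r$ be sufficiently small. Let $\sigma_p$ be a germ along $\{0\}\times K_r$ of holomorphically varying structures, compatible with conjugation, with $\sigma_0=\sigma$. In cases {\rm (H)} and {\rm (V)} assume that $\sigma_p-\sigma$ is exact on $M$. Then there is $\varphi\in\cD_P(K_r)$ such that $\varphi_p^*\sigma_p=\sigma$, and such that $\varphi_p=\id$ for every small $p$ with $\sigma_p=\sigma$.
\end{lemma}

\begin{proof}
Choose $r<s'<s$ such that $\sigma_p$ is represented on $K_s^\circ$, and this tube is Stein.

Consider cases (H) and (V). As $K_s^\circ$ is Stein and deformation retracts onto $M$, a closed holomorphic form on it which is exact on $M$ has a holomorphic primitive. To each such square integrable form assign its holomorphic primitive of least $L^2$ norm on $K_{s'}^\circ$. This operator is linear, commutes with conjugation and has closed graph, so it is bounded. It gives primitives $\eta_p$ of $\sigma_p-\sigma$ which are holomorphic in $p$ and vanish when $\sigma_p=\sigma$. Define $Y_t$ by
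\[
 \iota_{Y_t}(\sigma+t\,d\eta_p)=-\eta_p .
\]

In case (C), write $\sigma_p=\ker\vartheta_p$, where $\vartheta_p$ takes the value $1$ on the Reeb field of a fixed contact form $\vartheta_0$ for $\sigma$. Put $\theta_t=\vartheta_0+t(\vartheta_p-\vartheta_0)$. Let $Y_t$ be the unique section of $\ker\theta_t$ such that $\iota_{Y_t}d\theta_t+\vartheta_p-\vartheta_0$ vanishes on $\ker\theta_t$.

In either case $Y_t$ is holomorphic in $(p,z)$, and of size $O(\|p\|)$ near $K_r$. It vanishes when $\sigma_p=\sigma$. Its time one map is the required family.
\end{proof}

\begin{corollary}\label{adsplit}
In Proposition \ref{split}, if $\gamma$ is admissible, then $\alpha$ and $\beta$ may be chosen admissible.
\end{corollary}

\begin{proof}
As $\beta=\gamma\alpha$, the structures $\alpha_p^*\sigma$ and $\beta_p^*\sigma$ agree near $C_r$. They glue to a structure $\sigma_p$ near $(A\cup B)_r$. In cases (H) and (V) it is cohomologous to $\sigma$ on $M$, because $\alpha_p|_M$ is homotopic to the inclusion. Take $\varphi$ from Lemma \ref{moser}, and replace $(\alpha,\beta)$ by $(\alpha\varphi,\beta\varphi)$. Both now preserve $\sigma$, and they have the same flux. Multiply both on the right by $\psi_{-\Fl(\alpha)}$. Neither change affects $\beta\alpha^{-1}$.
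\end{proof}

\begin{corollary}\label{retract}
Let $r$ be sufficiently small. For every $f\in\cD_P(T_r)$ there is $f^\sharp\in\cG_P(T_r)$ such that $f^\sharp_p=f_p$ for every small $p$ at which $f_p$ preserves $\sigma$ and has zero flux.
\end{corollary}

\begin{proof}
Apply Lemma \ref{moser} to $f_p^*\sigma$, and put $f^\sharp=f\,\varphi\,\psi_{-\Fl(f\varphi)}$.
\end{proof}

\part{Analytic diffeomorphisms}\label{diffeos}

Throughout this part, $N$ is a normal subgroup of $\widetilde G$ whose image $N'$ in $G$ is non-trivial.

\section{Thickening modulo a normal subgroup}\label{thickening}

\subsection{Basic properties of the groups}

\begin{lemma}\label{approx}
In case {\rm (G)}, every smooth isotopy from the identity to an analytic diffeomorphism $f$ is homotopic, with fixed endpoints, to an analytic isotopy.
\end{lemma}

\begin{proof}
Approximate the isotopy in $C^1$ by the restriction $F:[0,1]\times M\to\R^d$ of a polynomial map. Add $(1-t)(\id-F_0)+t(f-F_1)$, and compose with $\varpi$. The result is an analytic isotopy which has the right endpoints and is $C^1$-close to the given one. Linear interpolation followed by $\varpi$ gives the homotopy.
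\end{proof}

\begin{theorem}\label{smooth}
In each of the four cases the group $G^\infty$ is simple. \qed
\end{theorem}

This is due to Thurston in cases (G) and (V) (see \cite{Thu74} and \cite{Ban97}), to Banyaga in case (H) \cite{Ban78}, and to Rybicki in case (C) \cite{Ryb10}.

\begin{corollary}\label{dense}
The subgroup $N'$ is dense in $G^\infty$.
\end{corollary}

\begin{proof}
Approximating time dependent potentials by analytic ones shows that $G$ is dense in $G^\infty$. The closure of $N'$ is normalised by $G$, and hence by $G^\infty$. It is non-trivial, so it is all of $G^\infty$.
\end{proof}

Fix $x\in M$ and a smooth chart at $x$ in which $\sigma$ is standard. By cutting off the potentials of linear vector fields, we obtain elements of $G^\infty$ which fix $x$ and have any prescribed differential in the following group:
\begin{equation}\label{isotropy}
\text{(G): }\mathrm{GL}_n^+(\R),\qquad \text{(H): }\mathrm{Sp}_n(\R),\qquad \text{(V): }\mathrm{SL}_n(\R),\qquad \text{(C): }\{(y,z)\mapsto(ty,t^2z)\}_{t>0}.
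\end{equation}
Here $\mathrm{Sp}_n(\R)$ is the symplectic group of $\R^n$, and $(y,z)\in\R^{n-1}\times\R$ are Darboux coordinates. Under each of these groups, the orbit of every covector accumulates at $0$.

\begin{corollary}\label{stretch}
For $h\in N'$ let $O_h$ be the open cone of non-zero covectors $\xi\in T_x^*M$, $x\in M$, such that $|\xi\circ(d_xh)^{-1}|<\frac18|\xi|$. These cones cover $T^*M\setminus0$.
\end{corollary}

\begin{proof}
For a given $\xi$ the inequality is an open condition on $h$. It is satisfied by some element of $G^\infty$, by \eqref{isotropy}. Now apply Corollary \ref{dense}.
\end{proof}

\subsection{The thickening theorem}

Let $f$ be an admissible family, and let $p$ be real and small. Then $t\mapsto f_{tp}|_M$ is an analytic isotopy, and we write $[f_p]\in\widetilde G$ for its class. This assignment respects products. It also respects conjugation by elements of $G$, which act on $\widetilde G$ through any of their lifts.

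\begin{definition}
Two admissible families with the same parameter space are \emph{congruent}, written $f\equiv g$, if $[f_p]N=[g_p]N$ for all real $p$ near $0$.
\end{definition}

Congruence is compatible with products, and $hfh^{-1}\equiv f$ for all $h\in N'$.

\begin{theorem}\label{thicken}
There is $r_0>0$ such that, for all $r\leq r_0$ and all $P$, every family in $\cG_P(T_r)$ is congruent to a family in $\cG_P(T_{3r})$.
\end{theorem}

\begin{proof}
By Corollary \ref{stretch} and a partition of unity on the cosphere bundle, we may write
\[
 |\xi|=\chi_1(\xi)+\dots+\chi_l(\xi),
\]
where each $\chi_j$ is smooth, non-negative, even, $1$-homogeneous, and supported in $O_{h_j}$ for some $h_j\in N'$.

Fix a large integer $m$. Starting from $|\xi|$, add the functions $\frac2m\chi_1,\dots,\frac2m\chi_l$ one at a time, and repeat this $m$ times. We arrive at $3|\xi|$. On the unit cosphere bundle, each intermediate function is within $O(1/m)$ in $C^2$ of $c|\xi|$ for some $c\in[1,3]$. For large $m$ these are therefore the support functions of strongly convex bodies
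\[
 T=K^0\subseteq K^1\subseteq\dots\subseteq K^{ml}=3T .
\]

Let $K\subseteq A$ be two consecutive bodies, with $H_A-H_K=\frac2m\chi_j$. Put $h=h_j$ and $Q=(dh)^{-1}(4T)$. On the support of $\chi_j$ we have
\[
 H_Q(\xi)=4\,|\xi\circ(dh)^{-1}|<\tfrac12|\xi|\leq\tfrac12H_K(\xi).
\]
Lemma \ref{bump} provides a Cartan pair $(A,B)$ with $A\cap B=K$ and $Q\subseteq B$.

Let $r$ be small and $f\in\cG_P(K_r)$. By Corollary \ref{adsplit} we have $f=\beta\alpha^{-1}$ with $\alpha\in\cG_P(A_r)$ and $\beta\in\cG_P(B_r)$. By Lemma \ref{stein},
\[
 A_r\subseteq T_{3r}\subseteq h(Q_r)\subseteq h(B_r).
\]
So $h\beta h^{-1}$ is an admissible family on $A_r$, and
\[
 f\equiv(h\beta h^{-1})\,\alpha^{-1}\in\cG_P(A_r).
\]
There are finitely many steps, each valid for all sufficiently small $r$. Performing them in turn proves the theorem.
\end{proof}

We fix such an $r_0$, small enough that Corollary \ref{retract} also holds for $r\leq r_0$.

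\section{Simplicity}\label{simplicity}

\subsection{The linearised problem}

Let $\nn\subseteq\g$ be the set of vector fields $\dot f(1)$, where $f\in\cG_\C(T_r)$ for some $r>0$, and $f\equiv\id$. Multiplying and reparametrising families shows that $\nn$ is a real linear subspace. It is invariant under $G$, because $N$ is normal. Considering $p\mapsto h\exp(pY)h^{-1}\exp(-pY)$ shows that
\begin{equation}\label{coinv}
 h_*Y-Y\in\nn\qquad\text{for all }h\in N',\ Y\in\g .
\end{equation}

Let $V_r$ be the space of bounded holomorphic vector fields on $T_{2r}^\circ$ whose restriction to $M$ lies in $\g\otimes\C$. It is a parameter space, since this condition is closed. The real subspaces $V_r^\R$ have union $\g$.

Taking time one maps gives a family $\exp\in\cG_{V_r}(T_r)$. For $r\leq r_0$, Theorem \ref{thicken} gives a congruent family $f\in\cG_{V_r}(T_{3r})$. Its derivative is a real operator $R_r:V_r\to V_r$ which factors boundedly through $V_{3r/2}$. By Montel's theorem $R_r$ is compact. The family $\nu^r=\exp\cdot f^{-1}$ satisfies
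\begin{equation}\label{fred}
 \nu^r\in\cG_{V_r}(T_r),\qquad \nu^r\equiv\id,\qquad \dot\nu^r=1-R_r .
\end{equation}

\begin{lemma}\label{ideal}
The subspace $\nn$ is an ideal of finite codimension in $\g$.
\end{lemma}

\begin{proof}
Let $r\leq r_0$. By \eqref{fred}, the subspace $\nn\cap V_r^\R$ contains $(1-R_r)V_r^\R$, which is closed and of finite codimension in $V_r^\R$. So $\nn\cap V_r^\R$ is itself closed and of finite codimension.

Writing $v=(1-R_r)v+R_rv$ shows that $V_r^\R\subseteq\nn+V_{3r/2}^\R$. Iterating this gives $\g=\nn+V_{r_0}^\R$. Hence $\nn$ has finite codimension in $\g$.

Let $Y\in\nn$ and $Z\in\g$. For small $r$ and $t$, the curve $t\mapsto\exp(tZ)_*Y$ is differentiable in $V_r^\R$, and lies in the closed subspace $\nn\cap V_r^\R$. So does its derivative at $0$, which is $-[Z,Y]$.
\end{proof}

\begin{proposition}\label{all}
We have $\nn=\g$.
\end{proposition}

\begin{proof}
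Diffeomorphisms preserving $\sigma$ act on $E$, and $D$ is equivariant. Choose $Y_1,\dots,Y_l\in\g$ spanning every tangent space. The operator $\Delta=\sum\mathcal L_{Y_j}^2$ on sections of $E$ is elliptic with analytic coefficients, and
\[
 D\circ\Delta=\Big(\sum\operatorname{ad}_{Y_j}^2\Big)\circ D .
\]
By Lemma \ref{ideal}, the operator $\sum\operatorname{ad}_{Y_j}^2$ acts on the finite dimensional space $\g/\nn$. It is annihilated there by some monic polynomial $q$ of positive degree. Thus $D$ maps $q(\Delta)\Gamma^\omega(E)$ into $\nn$.

Let $\lambda$ be a linear functional on $\g$ vanishing on $\nn$. The operator $q(\Delta)$ is elliptic. The kernel of its transpose is therefore a finite dimensional space of smooth sections of $E^*\otimes|\Lambda|$, where $|\Lambda|$ is the bundle of densities. An analytic section of $E$ annihilated by this kernel has the form $q(\Delta)u$ with $u$ smooth, and $u$ is analytic by elliptic regularity \cite{MN57}. So $\lambda\circ D$ vanishes on all such sections. It follows that there is an element $\kappa$ of the kernel with
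\[
 \lambda(Du)=\int_M\langle\kappa,u\rangle\qquad\text{for all }u\in\Gamma^\omega(E).
\]

By \eqref{coinv} and the density of analytic sections, $\kappa$ is invariant under $N'$. By Corollary \ref{dense} it is invariant under $G^\infty$.

In cases (G) and (C), the dilations in \eqref{isotropy} act on the fibre of $E^*\otimes|\Lambda|$ by non-trivial scalars, so $\kappa=0$. In case (V) this fibre is $\Lambda^2(\R^n)^*$, which has no non-zero $\mathrm{SL}_n(\R)$-invariants for $n\geq3$, so again $\kappa=0$. In case (H) the group $G^\infty$ is transitive on $M$, so $\kappa$ is a constant multiple of the symplectic volume. The constant is zero because $\int_M\kappa=\lambda(D1)=0$. In every case $\lambda=0$.
\end{proof}

We can now remove the derivative of a family while thickening it.

\begin{corollary}\label{flat}
For all sufficiently small $r$ and all $P$, every family in $\cG_P(T_r)$ is congruent to a family $g\in\cG_P(T_{3r})$ with $\dot g=0$.
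\end{corollary}

\begin{proof}
Put $V=V_{r_0}$ and $R=R_{r_0}$. As $1-R$ is Fredholm, there are $Y_1,\dots,Y_l\in V^\R$ and bounded real linear maps $S:V\to V$ and $t_j:V\to\C$ such that
\[
 v=(1-R)Sv+\sum_j t_j(v)Y_j\qquad\text{for all }v\in V .
\]
By Proposition \ref{all}, each $Y_j$ is the derivative of a one parameter admissible family $c^j\equiv\id$. These finitely many families are defined on a common tube $T_{r_1}$ with $r_1\leq r_0$. By \eqref{fred} the family
\[
 m_v=\nu^{r_0}_{Sv}\,c^1_{t_1(v)}\cdots c^l_{t_l(v)}
\]
lies in $\cG_V(T_{r_1})$, is congruent to $\id$, and has derivative $\dot m(v)=v$.

Now let $3r\leq r_1$ and $f\in\cG_P(T_r)$. Apply Theorem \ref{thicken} until the radius is at least $r_0$, restrict to $T_{r_0}$, and apply it once more. This gives a congruent family $f'\in\cG_P(T_{3r_0})$, whose derivative is a bounded real linear map $L:P\to V$. Put $g_p=m_{Lp}^{-1}f'_p$.
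\end{proof}

\subsection{Proof of the main theorems}

\begin{theorem}\label{constant}
Every admissible family is congruent to $\id$.
\end{theorem}

\begin{proof}
Let $f\in\cG_P(T_r)$, where we may assume that $r\leq r_0$ is small enough for Corollary \ref{flat}. Put $W=H^\infty(T_{2r}^\circ,\C^d)$. Apply Corollary \ref{retract} to the family $w\mapsto\varpi\circ(\id+w)$, and call the result $e\in\cG_W(T_r)$.

By Corollary \ref{flat}, the family $(p,w)\mapsto f_pe_w$ is congruent to some $g\in\cG_{P\times W}(T_{3r})$ with $\dot g=0$. The formula
\[
 \ell(p,w)=(g_{(p,w)}-\id)|_{T_{2r}^\circ}
\]
defines a germ of a holomorphic map $\ell:P\times W\to W$. It is compatible with conjugation, and vanishes at the origin together with its derivative.

The map $\varpi\circ(\id+\ell(p,w))=g_{(p,w)}$ preserves $\sigma$ and has zero flux. By the choice of $e$, it follows that $e_{\ell(p,w)}=g_{(p,w)}$. For small real $(p,w)$ the paths $t\mapsto\ell(tp,tw)$ and $t\mapsto t\,\ell(p,w)$ are homotopic in a small real ball of $W$. So we also have $[e_{\ell(p,w)}]=[g_{(p,w)}]$ in $\widetilde G$.

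By the implicit function theorem, for every small real $p$ there is a small real $w$ with $\ell(p,w)=w$. For this $w$,
\[
 [f_p][e_w]N=[g_{(p,w)}]N=[e_w]N .
\]
Hence $[f_p]\in N$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $(f_t)$ be an analytic isotopy, and let $\tilde f_t\in\widetilde G$ be the class of its restriction to $[0,t]$. Let $t_0$ lie in one of the closed intervals on which the isotopy is analytic. The analytic continuation of $p\mapsto f_{t_0+p}f_{t_0}^{-1}$ from that interval is a family on some tube. It is admissible by the identity theorem, and it represents $\tilde f_{t_0+p}\tilde f_{t_0}^{-1}$.

By Theorem \ref{constant}, the map $t\mapsto\tilde f_tN$ is locally constant on each interval, and hence constant on $[0,1]$. Thus $\tilde f_1\in N$, and $N=\widetilde G$.

Applying this to the preimage of a non-trivial normal subgroup of $G$ shows that $G$ is simple. The group $G$ is dense in the non-abelian group $G^\infty$, so the commutator subgroup of $\widetilde G$ has non-trivial image in $G$. Hence $\widetilde G$ is perfect. This proves Theorem \ref{B}. Theorem \ref{A} is case (G), by Lemma \ref{approx}.
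\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The time one maps of vector fields in $\g$ generate a non-trivial normal subgroup of $G$, which proves the first statement.

The homotopy fibre in 1 is connected. Its fundamental group consists of the homotopy classes of paths in $G^\infty$ from $\id$ to an element of $G$. By Lemma \ref{approx} this group is $\widetilde G$, which is perfect.

For 2, note that $G^\infty$ is connected, so $G^\infty$-bundles over a closed connected oriented surface are classified by $\pi_1G^\infty\subseteq\widetilde G$. Write the class of $Y$ as a product of $k$ commutators in $\widetilde G$. By adding trivial factors we may take $k$ to be at least the genus of $\Sigma$. The images of the $2k$ entries in $G$ define a flat bundle with analytic holonomy over a surface $\Sigma'$ of genus $k$, and this bundle has the same class as $Y$. It is therefore isomorphic to the pullback of $Y$ along any degree one map $\Sigma'\to\Sigma$.
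\end{proof}

\section*{Conventions and notation}
\addcontentsline{toc}{section}{Conventions and notation}

\begin{itemize}
\item \emph{Analytic} means real analytic, and \emph{smooth} means $C^\infty$. A map is analytic on a closed interval if it extends analytically to a neighbourhood of that interval.
\item Analytic objects on $M$ and their holomorphic extensions to $X$ are denoted by the same symbol.
\item A linear map between parameter spaces is \emph{real} if it commutes with conjugation.
\item We write $a\lesssim b$ if $a$ is at most a constant times $b$.
\item A statement quoted without proof ends with the symbol $\Box$.
\end{itemize}

\end{document}
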